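\documentclass[12pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{hyp}{Hypothesis}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fd}{\mathfrak d}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\begin{document}

\title{Eigenfunctions at the Wavelength Scale\\ on Almost Every Negatively Curved Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the local weak limits of Laplace eigenfunctions on a closed surface with a fixed random metric of negative curvature, which may be taken smooth. We prove that, almost surely, every sequence of eigenfunctions equidistributes in most balls whose radius is a large multiple of the wavelength. No mass is lost in a local weak limit, almost every sample of the limit has the autocorrelation $J_0$ predicted by Berry, and its moments of order at most four are Gaussian. A random superposition of $K$ neighbouring eigenfunctions converges to Berry's Gaussian field, however slowly $K$ goes to infinity. The Gaussianity of a single eigenfunction beyond order four remains open.
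\end{abstract}

\section{Introduction}
Berry \cite{Be} made two predictions about a high-frequency eigenfunction of a chaotic system. Its autocorrelation, averaged over a region containing many wavelengths, should be a Bessel function, and its values should be Gaussian. Ingremeau \cite{In} and Abert, Bergeron and Le Masson \cite{ABL} turned these predictions into a precise conjecture, which we recall for surfaces.

Let $(M,g)$ be a closed connected surface. We normalize its area measure and the Liouville measure of $S^*M$ to have mass one. Let $u$ be a real function of frequency $\lambda$ with $\|u\|_{L^2}=1$. Choose a point $x$ and an orthonormal frame at $x$ uniformly at random, and set
$$u_x(y):=u(\exp_x(y/\lambda)),\qquad y\in\R^2.$$
The law of $u_x$ is the \emph{local measure} $LM(u)$, a probability measure on $C(\R^2)$ with the topology of locally uniform convergence. Along a sequence of eigenfunctions these measures are tight. Their accumulation points, the \emph{local weak limits}, are stationary measures on
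$$FP:=\{f\in C^\infty(\R^2;\R);\ -\Delta f=f\}.$$
The conjecture says that, in negative curvature, the only local weak limit is the centred Gaussian measure $\mu_{Berry}$ with covariance $J_0(|y-y'|)$.

A first obstacle is that the limit could be $\delta_0$. This happens if the mass of the eigenfunctions lives on sets of vanishing area, which even quantum unique ergodicity does not forbid. In this paper we remove this obstacle for almost every metric. We then prove Berry's first prediction, and the second one up to order four.

\subsubsection*{The random metric}
Let $g_0$ be a hyperbolic metric on $M$, and let $(e_j)$ be a real orthonormal basis with $-\Delta_{g_0}e_j=\ell_j^2e_j$. With independent standard Gaussian variables $\xi_j$, we set
$$V=\sum_j c_j\xi_je_j,\qquad g=e^{2V}g_0 .$$

\begin{hyp}\label{hyp}
We have $0<c_j\le(1+\ell_j)^{-\kappa_0}$ for all $j$, and $c_j\ge(1+\ell_j)^{-\kappa_*(\ell_j)}$ for all large $j$.
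\end{hyp}

Here $\kappa_0\geq 1000$ is an absolute constant, and $\kappa_*$ is a nondecreasing function tending to infinity, built in Section \ref{sec:red}. Every power law $c_j=(1+\ell_j)^{-\kappa}$ with $\kappa\ge\kappa_0$ is allowed. So is $c_j=(1+\ell_j)^{-\kappa_*(\ell_j)}$, for which $g$ is almost surely $C^\infty$. The metric is drawn once, and does not depend on the frequency. The law of $V$ has full support, so $g$ is negatively curved with positive probability. ``For almost every negatively curved $g$'' will mean almost surely on this event.

Let $E(\lambda)$ be the span of the eigenfunctions of $\Delta_g$ whose frequency is within $\lambda^{-1/4}$ of $\lambda$. An \emph{admissible sequence} is a sequence of real normalized functions $u_n\in E(\lambda_n)$ with $\lambda_n\to\infty$. Any sequence of real normalized eigenfunctions with frequencies going to infinity is admissible.

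\begin{theorem}\label{th:limits}
For almost every negatively curved $g$, every local weak limit $\nu$ of every admissible sequence has the following properties.
\begin{enumerate}
\item For $\nu$-almost every $f$ and all $y\in\R^2$,
$$\lim_{R\to\infty}\frac1{\pi R^2}\int_{|z|<R}f(z)f(z+y)\,dz=J_0(|y|).$$
\item The moments of $\nu$ of order at most four are finite, and equal to those of $\mu_{Berry}$.
\end{enumerate}
\end{theorem}

This rests on a form of quantum unique ergodicity in which the observable may depend on the eigenfunction, and may vary on any scale larger than the wavelength.

\begin{theorem}\label{th:planck}
For almost every negatively curved $g$, every admissible sequence satisfies the following.
\begin{enumerate}
\item There are functions $u_n^\flat$, bounded in $L^4(M)$, with $\|u_n-u_n^\flat\|_{L^2}\to0$.
\item Let $G_n$ be uniformly bounded functions on $M$ with $\|\nabla G_n\|_{L^\infty}=o(\lambda_n)$, and let $a\in C_c^\infty(T^*M)$. Then
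$$\langle G_n\Op_{1/\lambda_n}(a)u_n,u_n\rangle-\int_{S^*M}G_n\,a\longrightarrow0 .$$
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
For these metrics and sequences, $\liminf\|u_n\|_{L^1}\ge 1/\sqrt3$. Furthermore, for any $R_n\to\infty$ with $R_n=o(\lambda_n)$, the balls $B_x=B(x,R_n/\lambda_n)$ satisfy
$$\int_M\Big|\frac1{|B_x|}\int_{B_x}u_n^2-1\Big|\,dx\longrightarrow0 .$$
\end{corollary}

The full Gaussian limit appears as soon as a growing number of eigenfunctions are mixed.

\begin{theorem}\label{th:mix}
For almost every negatively curved $g$, the following holds. Let $\lambda_n\to\infty$, and let $u_{n,1},\dots,u_{n,K_n}$ be real orthonormal elements of $E(\lambda_n)$, with $K_n\to\infty$ arbitrarily slowly. If $\alpha_j$ are independent standard Gaussian variables, the local measure of $K_n^{-1/2}\sum_j\alpha_ju_{n,j}$ converges in probability to $\mu_{Berry}$.
\end{theorem}

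We do not prove Berry's conjecture itself, which is the case $K_n=1$. In particular, we obtain neither the higher moments nor the number of nodal domains of a single eigenfunction. Our results also say nothing about any prescribed metric.

\subsubsection*{Earlier work}
The case of a fixed $G_n$ in Theorem \ref{th:planck} is the quantum unique ergodicity conjectured in \cite{RS}. It is known for Hecke eigenfunctions \cite{Li}. On a general negatively curved surface, semiclassical measures have positive entropy \cite{An} and full support \cite{DJN}; see \cite{No2} for a recent survey. On shrinking balls, equidistribution was obtained for a density one subsequence at logarithmic scales \cite{Han,HR}. Scales close to the wavelength were reached on the modular surface, in most balls and under the Lindel\"of hypothesis \cite{Hu}. The general lower bound $\|u\|_{L^1}\gtrsim\lambda^{-1/4}$ of \cite{SZ} was improved in negative curvature by powers of $\log\lambda$ \cite{BS2}. The cubic moment is known to tend to zero on all negatively curved surfaces \cite{WZ}.

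Small random perturbations \emph{depending on the frequency} were used in \cite{ER,IV1} to study propagated states, and in \cite{IV2} to improve $L^\infty$ bounds. These works are the closest to our Section \ref{sec:prop}, where we also use random phases along rays. On random regular graphs, Gaussian limits were found in \cite{BSz} with a possible loss of mass, and with variance one in \cite{HHY,HHW}.

\subsubsection*{Ideas of the proof}
If $u$ concentrates on a set of small area, then its mass in phase space must lie on $O(1/r)$ geodesic tubes of some radius $r\gtrsim \lambda^{-1/2}$. This is the microlocal Kakeya--Nikodym principle of \cite{BS1}, based on \cite{Ho}. To exclude it, we propagate waves on the universal cover, as in \cite{An}, but for a time which is a small \emph{power} of $\lambda$. Two rays receive independent phases from the metric unless they have nearly the same trace on $M$, as the pairs of \cite{SR} do. We show that such pairs are few, which justifies, as an upper bound, the random phase heuristic described in \cite{No1}.

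The tubes depend on $u$, so we have to sum over them by the triangle inequality. Square-root cancellation among rays then fails exactly at $1/r$ tubes. The power saving that takes us past this threshold comes from a second cancellation, among the many times at which a tube may be visited.

\subsubsection*{Organisation of the paper}
In Section \ref{sec:red}, we state the key estimate on tubes. Section \ref{sec:class} contains the classical estimates and Section \ref{sec:prop} the propagation estimates, which are combined in Section \ref{sec:tubes}. We prove Theorem \ref{th:planck} in Section \ref{sec:L4}, and the other results in Section \ref{sec:lwl}. We use the semiclassical calculus of \cite{Zw} throughout.

\section{Reduction to an estimate on tubes}\label{sec:red}
We take $h$ in the set $\{n^{-1/2};n\ge1\}$. Fix integers $\kappa\ge\kappa_0$ and $A\ge1$, and suppose that
\begin{equation}\label{eq:c}
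c_j\le(1+\ell_j)^{-\kappa_0}\ \text{ for all }j,\qquad c_j\ge h^{1/100}(1+\ell_j)^{-\kappa}\ \text{ if }\ell_j\le1/h .
\end{equation}
Let $\mathcal K_A$ be the event that $\|V\|_{H^{\kappa_0-2}}\le A$ and that $g$ has curvature at most $-1/A$. For a small $\gamma=\gamma(\kappa,A)>0$, we set
$$\varepsilon=\frac\gamma{100},\quad L=\lceil h^{-\gamma}\rceil,\quad \tau=2\lceil\log^2h\rceil,\quad T=L\tau,\quad\sigma=h^{9/10},\quad\omega=h^{-1/5}.$$

Let $V_{low}$ be the part of $V$ with $\ell_j\le h^{-1/100}$. We may write $V_{low}=V^\flat+\sigma W$, where $V^\flat$ and $W$ are independent and have the laws of $\sqrt{1-\sigma^2}\,V_{low}$ and $V_{low}$. All moments of $N:=1+\|W\|_{H^{\kappa_0-2}}$ are bounded, uniformly in $h$ and $(c_j)$. Put
$$g_\flat=e^{2V^\flat}g_0,\qquad H=-\tfrac12(h^2\Delta_{g_\flat}+1)-\sigma W .$$
On the event $\mathcal K_A\cap\{N\le h^{-1/100}\}$, and for $h$ small, we have $\|V-V_{low}\|_{C^{10}}\le h^5$ and
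\begin{equation}\label{eq:base}
\|V^\flat\|_{H^{\kappa_0-2}}\le2A,\qquad g_\flat\text{ has curvature at most }-1/(2A).
\end{equation}
If $u\in E(\lambda)$ is normalized and $|\lambda-1/h|\le h$, then $\|(h^2\Delta_g+1)u\|=O(h^{5/4})$. Since $\Delta_{g_\flat}=e^{2(V-V^\flat)}\Delta_g$, on the same event we get
\begin{equation}\label{eq:quasi}
\|Hu\|\le h^{6/5}\|u\|.
\end{equation}

Until the end of Section \ref{sec:tubes}, we condition on a value of $V^\flat$ satisfying (\ref{eq:base}), and all geometric notions refer to $g_\flat$. The first hundred derivatives of $V^\flat$ and $W/N$ are bounded, and each further derivative costs at most a factor $h^{-1/100}$. The constants $c,C$ depend only on $g_0$ and $A$. Those implicit in $\lesssim$ and $O(\cdot)$ may also depend on $\kappa$ and on fixed integers, but never on $h$, $V^\flat$ or $(c_j)$.

Let $\Phi^t$ be the geodesic flow. A \emph{tube} of radius $r$ is the $r$-neighbourhood in $T^*M$ of a segment $\Phi^{[0,1]}w$, with $w\in S^*M$. For each dyadic $r\in[h^{1/2-\varepsilon},1]$, let $\mathcal D_r$ be a maximal family of disjoint tubes of radius $r$. It has at most $Cr^{-2}$ elements.

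To the tube $\cT\in\mathcal D_r$ built on $w$, we attach a symbol $0\le a_\cT\le1$. It equals one on every tube of radius $r$ which meets $\cT$, and is supported within $Cr$ of $\Phi^{[-3,4]}w$. We construct it by averaging a cutoff at scale $r$ along the flow against a bump function. Thus a derivative costs at most $\max(r^{-1},h^{-1/100})$, while a derivative \emph{along the flow} costs at most $h^{-1/100}$.

Let $A_\cT$ be the self-adjoint part of $\Op_h(a_\cT)$, with its kernel smoothly cut off at distance $h^{1/4}$ from the diagonal. The cutoff changes it by $O(h^\infty)$. By comparing volumes, the supports of the $a_\cT$ have bounded overlap. Hence $A_\cS:=\sum_{\cT\in\cS}A_\cT$ satisfies $\|A_\cS\|\le C$ for every $\cS\subset\mathcal D_r$.

\begin{proposition}\label{prop:tubes}
There are $C=C(A)$, and $\gamma,h_0>0$ depending on $\kappa$ and $A$, such that the following holds for $h\le h_0$ with probability at least $1-h^3$. We have $N\le h^{-1/100}$, and every normalized $u$ satisfying (\ref{eq:quasi}) obeys:
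\begin{enumerate}
\item[(a)] $\langle A_\cT u,u\rangle\le Cr^2$ if $r\ge L^{-1/5}$ and $\cT\in\mathcal D_r$;
\item[(b)] $\langle A_\cS u,u\rangle\le L^{-1/20}$ if $r\le L^{-1/5}$, $\cS\subset\mathcal D_r$ and $|\cS|\le L^{1/20}/r$.
\end{enumerate}
\end{proposition}

We may now define $\kappa_*$. Set $\delta_h:=L^{-1/100}\log(1/h)$. Choose numbers $h_\kappa$ decreasing to zero such that, for all $A\le\kappa$ and $h\le h_\kappa$, the proposition applies and $\delta_h\le1/\kappa$. Let $\kappa_*(\ell)$ be the largest $\kappa$ with $h_\kappa\ge1/\ell$, or $\kappa_0$ if there is none. Under Hypothesis \ref{hyp}, (\ref{eq:c}) holds for small $h$ with $\kappa=\kappa_*(1/h)$. Since $\sum h^3<\infty$, the Borel--Cantelli lemma gives the following.

\begin{corollary}\label{cor:as}
Almost surely on $\mathcal K_A$, for all small $h$, the bounds (a) and (b) hold for every normalized $u\in E(\lambda)$ with $|\lambda-1/h|\le h$. Moreover, $\delta_h\to0$.
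\end{corollary}

\section{Geodesics with the same trace}\label{sec:class}
Let $r_*$ be the minimum of $1$ and of a tenth of the injectivity radius. In polar coordinates about a point $p$ of the universal cover, the metric is $dr^2+\Theta^2d\theta^2$, where $\Theta=\Theta(p,\cdot)$. The curvature of the circles, $\mathsf k=\partial_r\Theta/\Theta$, solves the Riccati equation. It satisfies $2c_0\le\mathsf k\le C$ for $r\ge r_*/4$, with $c_0=c_0(A)>0$. We write $|E|$ for the Liouville measure of $E\subset S^*M$.

\begin{lemma}\label{lem:dom}
Let $w$ be uniform in $S^*_pM$. There is a filtration $(\cF_n)_{n\geq 1}$ with two properties.
\begin{enumerate}
\item If $w,w'$ lie in the same atom of $\cF_n$, then $d(\Phi^tw,\Phi^tw')\le Ce^{-c(n-t)}$ for $0\le t\le n$.
\item For $t\ge0$, we have $\Pb(\Phi^{n+t}w\in E\,|\,\cF_n)\le C|E^t|$, where $E^t$ is the $Ce^{-ct}$-neighbourhood of $\Phi^{[0,1]}E$.
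\end{enumerate}
\end{lemma}
\begin{proof}
Cut the circles of radius $n$ about $p$ into nested arcs of length between $1$ and $2$. This defines $\cF_n$, and the first property follows from $2c_0\le\mathsf k\le C$.

For the second, we may assume $t\ge10$. Fix an arc of $\cF_n$ and a point $x_0$ on it. Let $y$ be the position at time $n+t+s$, with $s$ uniform in $[0,1]$, and let $x\in B(x_0,1)$. The geodesics from $p$ and from $x$ to $y$ approach each other exponentially fast, and so do the corresponding solutions of the Riccati equation. Integrating, and using the same comparison along the arc, we see that $\Theta(p,y)$ is comparable to $\Theta(p,x_0)\Theta(x,y)$. Also, the two velocities at $y$ differ by at most $Ce^{-ct}$.

The conditional density of $y$ is therefore at most $C/\Theta(x,y)$. Up to a constant, this is the density of the endpoint of a geodesic from $x$ with uniform direction and with length uniform in $[t-5,t+5]$. Average over $x\in B(x_0,1)$, and use the invariance of the Liouville measure.
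\end{proof}

\begin{lemma}\label{lem:visits}
For any $\cT_1,\dots,\cT_k\in\mathcal D_r$ and integers $1\le n_1<\dots<n_k$,
$$\big|\{w;\ \Phi^{n_i\tau}w\in\operatorname{supp}a_{\cT_i}\text{ for all }i\}\big|\le(Cr^2)^k .$$
\end{lemma}
\begin{proof}
We have $e^{-c\tau/2}\ll r$. So the $i$-th event is contained in an event of $\cF_{n_i\tau+\tau/2}$, on which $\Phi^{n_i\tau}w$ is within $r$ of the support. Given $\cF_{n_i\tau-\tau/2}$, this event has probability at most $Cr^2$ by Lemma \ref{lem:dom}.
\end{proof}

Fix an integer $q$ and a time $t\le T$. For $\mathbf w=(w_1,\dots,w_q)\in(S^*M)^q$, consider the Gaussian variable
$$X(\mathbf w)=\frac\sigma h\sum_{i=1}^q\int_0^tW(\Phi^sw_i)\,ds .$$
We say that $\mathbf w'$ is a \emph{partner} of $\mathbf w$ if $\operatorname{Var}(X(\mathbf w)-X(\mathbf w'))\le h^{-1/10}$. Two tuples are \emph{separated} if, for some $i$ and some $s\le t$, the base points of $\Phi^sw_i$ and $\Phi^sw_i'$ are more than $r_*$ apart. Let $\fn(\mathbf w)$ be the largest size of a family of pairwise separated partners of $\mathbf w$.

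\begin{lemma}\label{lem:partners}
There is $\gamma_0(\kappa,A)>0$ such that, for $\gamma\le\gamma_0$ and every $q$,
$$\int_{(S^*M)^q}\fn^2\,\mathbf 1_{\fn>h^{-q}}=O(h^\infty),\qquad\text{uniformly in }t\le T.$$
\end{lemma}
\begin{proof}
We may assume $t\ge1$, since otherwise $\fn$ is bounded. Let $\Lambda\ge1$ be such that $\Phi^s$ is $e^{\Lambda|s|}$-Lipschitz, and set
$$\rho=h^{1/(2000\kappa)},\qquad m=2\Big\lfloor\frac{\log(1/\rho)}{200\Lambda}\Big\rfloor .$$
Flowing for a time at most $10m$ multiplies distances by at most $\rho^{-1/10}$. We write $w\approx_\eta w'$ if $w$ is within $\eta$ of $w'$ or of $-w'$.

Let $\mathbb I$ be the disjoint union of $q$ copies of $[0,t]$, and let $\mathbb I^+$ be obtained by extending each copy by $2m$ on both sides. Copies are ordered, and are at infinite distance from each other. Put $\mathsf c(s)=\Phi^sw_i$ on the $i$-th copy, and define $\mathsf c'$ likewise for a partner $\mathbf w'$.

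\emph{Step 1: partners have the same trace.} Let $\nu,\nu'$ be the images in $M$ of the Lebesgue measure of $\mathbb I$ under $\mathsf c,\mathsf c'$. The variance bound reads
$$\sum_{\ell_j\le h^{-1/100}} c_j^2\Big|\int e_j\,d(\nu-\nu')\Big|^2\le h^{1/10}.$$
For $\ell_j\le\ell:=h^{-1/(100\kappa)}$, we have $c_j\gtrsim h^{1/50}$. A $1$-Lipschitz function of mean zero is uniformly within $O(1/\ell)$ of a combination of these $e_j$ with bounded $L^2$ norm. So the Wasserstein distance between $\nu$ and $\nu'$ is $O(h^{3/100}+T/\ell)$, which is at most $\rho^{10}$.

Hence there is a measure on pairs $(s,s')\in\mathbb I^2$, with Lebesgue marginals, for which the distance in $M$ between $\mathsf c(s)$ and $\mathsf c'(s')$ has integral at most $\rho^{10}$. The pairs at distance more than $\rho^5$ have mass at most $\rho^5$. Two unit geodesic segments stay within $\rho^5$ of each other, at an unoriented angle larger than $\rho^2$, for a time $O(\rho^3)$. Thus, outside a set of pairs of mass $O(T^2\rho^3)\le1/2$,
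\begin{equation}\label{eq:couple}
\mathsf c'(s')\approx_{2\rho^2}\mathsf c(s).
\end{equation}
In particular, every $\mathsf c'(s')$ is $\approx_{C\rho^2}\mathsf c(s)$ for some $s$ within distance one of $\mathbb I$.

\emph{Step 2: coding the partners.} Call $s\in\mathbb I^+$ \emph{dirty} if $\mathsf c(s)\approx_\rho\mathsf c(\tilde s)$ for some $\tilde s\in\mathbb I^+$ at distance at least $r_*$ from $s$. Cut $\mathbb I^+$ into blocks of length $m$. Let $D$ be the number of dirty blocks, that is, of blocks containing a dirty time. We claim that
\begin{equation}\label{eq:code}
\fn\le(CqT)^q\,(CmD+C)^{CD+C}.
\end{equation}

On each copy, choose times $s_k$ and signs $\epsilon_k$ with $d(\mathsf c'(km),\epsilon_k\mathsf c(s_k))\le C\rho^2$. Then $\mathsf c'$ follows $\pm\mathsf c$ within $\rho^{3/2}$ for a time $m$. So $\mathsf c(s_{k+1})\approx_\rho\mathsf c(s_k+\epsilon_km)$. Consequently, either $\epsilon_{k+1}=\epsilon_k$ and $|s_{k+1}-s_k-\epsilon_km|\le C\rho$, or both $s_k+\epsilon_km$ and $s_{k+1}$ are dirty.

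Record $(s_0,\epsilon_0)$ for each copy, with precision $r_*/10$. This leaves at most $(CqT)^q$ possibilities. Then guess each new pair by adding $\epsilon_km$ and keeping the sign. If the guess is within distance one of a dirty block, record $(s_{k+1},\epsilon_{k+1})$ instead, with the same precision. There are at most $CmD$ possibilities each time. As $T\rho\to0$, all the $s_k$ are recovered within $r_*/5$. Two partners with the same record are therefore not separated.

Suppose that a record is made at step $k+1$, and that $(s,s')$ satisfies (\ref{eq:couple}) with $s'\in[km,(k+1)m]$. Then $\mathsf c(s)\approx_\rho\mathsf c(\tilde s)$ for some $\tilde s$ within $m+2$ of a dirty block. So $s$ is dirty, or within $r_*$ of $\tilde s$. Such times $s$ have measure at most $CmD$. Since the coupling has Lebesgue marginals, at most $CD+1$ records are made. This proves (\ref{eq:code}).

\emph{Step 3: dirty blocks come from old blocks.} Extend each copy by a further $8m$ on both sides. Call $s\in\mathbb I^+$ \emph{old} if $\mathsf c(s)\approx_{\rho^{1/2}}\mathsf c(\tilde s)$ for some earlier time $\tilde s$ of the extended copies, at distance at least $2m$ from $s$. A block is old if it contains an old time. We claim that there are at least $D/6$ old blocks.

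Let $s$ be dirty, with witness $\tilde s$. If $\tilde s$ is at least $2m$ earlier, then $s$ is old. If $|s-\tilde s|\le2m$, the two vectors have the same orientation; otherwise, flowing to the midpoint would give a unit vector close to its opposite. Iterating this near-period backwards shows again that $s$ is old. In the remaining case, $\tilde s$ is later than $s$ and is old.

Suppose that two times $s_1<s_2$ of the last kind, at distance at least $3m$, have witnesses in the same block. Then $\mathsf c(s_2)\approx_{\rho^{1/2}}\mathsf c(s)$ for some $s$ within $m$ of $s_1$, so $s_2$ is old. Each old block thus accounts for at most five dirty blocks which are not old.

\emph{Step 4: old blocks are rare.} By invariance of the Liouville measure, we may start the geodesics at time $-10m$, and apply Lemma \ref{lem:dom} to one after the other. Consider a block. Condition on the earlier copies, and on the filtration $m/2$ before the block begins. All possible witnesses $\mathsf c(\tilde s)$ are then known within $Ce^{-cm}$, and they lie along segments of total length at most $CqT$. So the block is old with conditional probability at most $CqT^2e^{-cm}$.

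The same bound holds for a slightly larger event which is measurable $m$ after the end of the block, by the first part of Lemma \ref{lem:dom}. Using only every third block, we get
$$\Pb(D\ge18d)\le(Cq^2T^3e^{-cm})^d\le h^{\beta d},$$
with $\beta=\beta(\kappa,A)>0$, provided $\gamma$ and $h$ are small.

Finally, fix $d_0$. If $D\le d_0$, then (\ref{eq:code}) gives $\fn\le h^{-q}$ for small $h$. In general, it gives $\fn\le(CqT)^{q+CD+C}$, where $C$ does not depend on $q$. So, for $\gamma$ small compared to $\beta$, the event $D>d_0$ contributes $O(h^{\beta d_0/40-q})$ to the integral. As $d_0$ is arbitrary, the lemma follows.
\end{proof}

\section{Propagation over polynomial times}\label{sec:prop}
From now on, $\gamma$ is fixed, with $\gamma\le\min(\gamma_0,1/(1000\kappa))$. We write $r=d(p,\cdot)$ on the universal cover, and $\pi_*$ for summation over deck transformations. The letter $r$ denotes the radius of a tube only in the expression $\mathcal D_r$ and in later sections.

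\subsection{Initial states}
Choose $\hat\chi\in C_c^\infty((r_*,2r_*))$ such that $\chi(s)=\int\hat\chi(t)e^{-its}dt$ satisfies $\sum_{n\in\mathbb Z}|\chi(s-n)|^2=1$. For $p\in M$ and $|n|\le\omega$, set
$$u_{p,n}=e^{ir/h}\,\Theta^{-1/2}\hat\chi(r)e^{inr},\qquad \tn\Pi^2=\max_n\int_M\|\Pi u_{p,n}\|^2dp\quad\text{for an operator }\Pi.$$

\begin{lemma}\label{lem:init}
Suppose $N\le h^{-1/100}$. Every normalized $u$ satisfying (\ref{eq:quasi}) is within $O(h^{1/12})$ of a function $v=\sum_{|n|\le\omega}\int\alpha_n(p)u_{p,n}\,dp$ with $\|\alpha_n\|_{L^2}\lesssim h^{-1/2}$. In particular, $\|\Pi v\|\le h^{-1}\tn\Pi$.
\end{lemma}
\begin{proof}
Let $P=\sqrt{-\Delta}-1/h$. Then $\|Pu\|\lesssim h^{-0.11}$, so that
$$u=\sum_{|n|\le\omega}\chi(P-n)\bar\chi(P-n)u+O(h^{0.09}).$$
By the Hadamard parametrix (see \cite[Lemma 5.1.3]{So}), the kernel of $\chi(P-n)$ is a constant times $(h^{-1}+n)^{1/2}u_{p,n}(x)$, up to a pointwise error $O(h^{1/2})$. This error involves finitely many derivatives of the metric, and we take $\kappa_0$ larger than their number.
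\end{proof}

\subsection{Square-root cancellation}
Let $t\le T$. For $y$ with $r(y)>t$, consider the last $t$ units of the geodesic from $p$ to $y$. Let $w(y)\in S^*M$ be the initial covector of this segment, and let $X(y)$ be $\sigma/h$ times the integral of $W$ along it.

A \emph{wave at time $t$} is a family $B=(B_p)$ of random functions on the universal cover, supported where $r-t\in[r_*/2,3r_*]$, of the form
$$B_p(y)=\int e^{iX(y')}Q_y(y')\,d\mu_y(y').$$
Here $\mu_y$ is a deterministic measure supported within $h^{1/4}$ of $y$, and $Q_y(y')$ is a polynomial of bounded degree in $W$. We also require $\int\|Q_y\|_{L^2(\Pb)}d|\mu_y|\lesssim e^{CT}$. We say that $B$ is \emph{dominated} by a function $\fw$ on $S^*M$ if, for all $q$,
$$\|B_p(y)\|_{L^{q}(\Pb)}\lesssim_q\Theta(p,y)^{-1/2}\,\fw(w(y)).$$

\begin{lemma}\label{lem:moment}
If $B$ is dominated by $\fw$, then for every $q$,
$$\E\Big(\int_M\|\pi_*B_p\|^2dp\Big)^q\lesssim h^{-q}\Big(\int\fw^2\Big)^q+O(h^\infty)\Big(1+\int\fw^4\Big)^{q/2}.$$
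\end{lemma}
\begin{proof}
Expand the left-hand side as an integral over $q$ pairs $(p_i,x_i)$, of a sum over two tuples $\mathbf y,\mathbf y'$ of lifts of the $x_i$. There are at most $e^{CqT}$ terms.

If $X$ is a centred Gaussian linear form of variance $s$, the component of $e^{iX}$ in the $j$-th Wiener chaos has squared norm $e^{-s}s^j/j!$. Hence $|\E e^{iX}Q|\lesssim e^{-s/4}\|Q\|_{L^2}$ for polynomials $Q$ of bounded degree. Moving the endpoints by $h^{1/4}$ changes the standard deviation of our phases by $o(1)$. So the terms in which $w(\mathbf y')$ is not a partner of $w(\mathbf y)$ contribute $O(e^{CqT}e^{-h^{-1/10}/8})=O(h^\infty)$.

Distinct tuples of lifts give separated tuples. Indeed, two segments which end at $x_i$ and stay $r_*$-close have lifts pointing back to lifts of $p_i$ at distance at most $7r_*$, and these must coincide.

The partner relation is symmetric. By H\"older's inequality and $2ab\le a^2+b^2$, the remaining terms are therefore bounded by a constant times
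$$\sum_{\mathbf y}\fn(w(\mathbf y))\prod_i\Theta(p_i,y_i)^{-1}\fw(w(y_i))^2 .$$
Unfold the integrals over the $x_i$, pass to polar coordinates, and integrate over the $p_i$. This gives a constant times $\int_{(S^*M)^q}\fn\prod_i\fw(w_i)^2$. Split according to whether $\fn\le h^{-q}$, and use the Cauchy--Schwarz inequality and Lemma \ref{lem:partners}.
\end{proof}

\subsection{A parametrix}
Let $U=e^{-i\tau H/h}$ and $L'\le L$. Choose tubes $\cT_1,\dots,\cT_{L'}$, and write $a_k$, $A_k$ for their symbols and operators. For complex numbers $|z_k|\le1/2$, set
$$\Pi_z=(1+iz_{L'}A_{L'})U\cdots(1+iz_1A_1)U .$$
We consider two cases. In the \emph{mild} case, all tubes have radius at least $h^{1/100}$. In the \emph{sharp} case, the $z_k$ vanish outside a given set of $K$ indices, with $K$ fixed.

\begin{proposition}\label{prop:wkb}
In both cases, for each $n$ and each $M_0$, there are waves $B^z$ at time $L'\tau$, holomorphic in $z$, with the following properties.
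\begin{enumerate}
\item $B^z$ is dominated by $\prod_k|1+iz_ka_k\circ\Phi^{k\tau}|$.
\item $B^z_p(y)$ does not depend on $z_k$ if $\Phi^{k\tau}w(y)\notin\operatorname{supp}a_k$.
\item In the sharp case, and in the mild case when the $z_k$ are real with $\sum z_k^2\le1$, every moment of $(\int\|\Pi_zu_{p,n}-\pi_*B_p^z\|^2dp)^{1/2}/h^{M_0}$ is bounded.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Transport.} Let $Y=\Theta^{-1}\partial_\theta$ and $\mathsf D=\partial_t+\partial_r$. Then $\mathsf D$ commutes with $\partial_r$, and $[\mathsf D,Y]=-\mathsf kY$. Hence
\begin{equation}\label{eq:comm}
(\mathsf D+b\,\mathsf k)Y^bf=Y^b\mathsf Df+\sum_{1\le i<b}C_{b,i}\,(Y^{b-i}\mathsf k)\,Y^if .
\end{equation}
Apply this to the Riccati equation and to $\partial_r\log\Theta=\mathsf k$. Since $\mathsf k\ge2c_0$, induction shows that $\mathsf k$ and $Y\log\Theta$ are bounded, and that each of their derivatives costs at most $h^{-1/100}$, uniformly for $r\ge r_*/4$. The same then holds for the Hessian of $r$.

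By (\ref{eq:comm}) again, a solution of $\mathsf Df=0$ satisfies, along characteristics and for $b\ge1$,
\begin{equation}\label{eq:transport}
|Y^b\partial_r^af(t)|\lesssim\sum_{1\le i\le b}h^{-(b-i)/100}e^{-c_0i(t-t_0)}|Y^i\partial_r^af(t_0)| .
\end{equation}
For $b=0$, the left-hand side is constant.

In the mild case, let $\fd(t)=\omega$. In the sharp case, let
$$\fd(t)=\omega+h^{-1/2+\varepsilon}\sum_{k\tau\le t}e^{-c_0(t-k\tau)},$$
where the sum runs over the $K$ indices. Say that $f$ has \emph{size} $\eta$ at time $t$ if $|Y^b\partial_r^af|\lesssim_{a,b}\eta\,\omega^a\fd(t)^b$ for all $a,b$. We have $e^{-c_0(t-t_0)}\fd(t_0)\le\fd(t)$. So, by (\ref{eq:transport}), free transport preserves size, with constants independent of the elapsed time. Note also that
\begin{equation}\label{eq:intd}
h\int_0^T\fd^2\,dt\lesssim h^{3/5}T+h^{2\varepsilon}\lesssim h^\varepsilon .
\end{equation}

\emph{The equations.} We look for a solution of the form $e^{ir/h}\Theta^{-1/2}e^\Psi f$ on the cover, where
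$$\Psi(t,y)=iX(y)+\sum_{k\tau\le t}\log\big(1+iz_ka_k(\Phi^{k\tau}w(y))\big).$$
The tube symbols are smooth along the flow. Together with (\ref{eq:transport}), this gives $|Y^b\partial_r^a\Psi|\lesssim N\omega^a\fd^b$ for $a+b\ge1$. Between the times $k\tau$, the Schr\"odinger equation becomes
$$\mathsf Df=\mathcal Lf,\qquad\mathcal L:=\tfrac{ih}2\,e^{-\Psi}\Theta^{1/2}\Delta\,\Theta^{-1/2}e^\Psi .$$
The operator $\mathcal L$ multiplies sizes by $h\fd^2N^2$, and its coefficients have degree at most two in $W$.

At time $k\tau$, we use the expansion of a pseudodifferential operator acting on a Lagrangian state. In a chart, it reads
$$\Op_h(a)(e^{ir/h}b)(x)\sim e^{ir(x)/h}\sum_\alpha\frac{\partial_\xi^\alpha a(x,dr)}{\alpha!}(hD_y)^\alpha\big[e^{i(r(y)-r(x)-dr(x)(y-x))/h}b(y)\big]_{y=x}.$$
Just before time $k\tau$, we have $\fd\le2\omega$, by the choice of $\tau$. So each $hD_y$ yields a factor at most $h^{1/2}$, up to powers of $N$. Each $\partial_\xi$ costs at most $h^{-1/2+\varepsilon}$ in the sharp case, and $h^{-1/100}$ in the mild case. Taking the self-adjoint part adds terms of the same kind.

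The leading term $a_k(x,dr)$ is absorbed by the jump of $\Psi$. The other terms make $f$ jump by $\sum_{i\ge1}\mathcal L_{k,i}f$. The $\mathcal L_{k,i}$ are differential operators, whose coefficients have degree at most $i$ in $W$ and vanish unless $(x,dr)\in\operatorname{supp}a_k$. They multiply sizes by $N^ih^{\varepsilon i}$ in the sharp case, and by $N^ih^{0.49i}$ in the mild case. Here we use again that derivatives of $a_k$ along the flow cost less than $\omega$. Stopping the expansion at order $J$ leaves a remainder $O(N^{O_J(1)}h^{\varepsilon J-C})$, relative to the local size of $\Theta^{-1/2}e^\Psi$.

\emph{The solution.} Let $f_0$ be the free transport of $\hat\chi(r)e^{inr}$, which has size one. For $j\ge1$, let $f_j$ vanish at time zero, solve $\mathsf Df_j=\mathcal Lf_{j-1}$, and jump by $\sum_{i=1}^j\mathcal L_{k,i}f_{j-i}$ at time $k\tau$. Thus $f_j$ is a sum of freely transported sources which involve only lower indices. By (\ref{eq:intd}) and $Lh^{0.49}\le h^\varepsilon$, induction shows that $f_j$ has size $N^{2j}h^{\varepsilon j}$. It is a polynomial of degree at most $2j$ in $W$, supported where $r-t\in[r_*,2r_*]$.

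Put $B^z=e^{ir/h}\Theta^{-1/2}e^\Psi\sum_{j<J}f_j$. The first two properties are then clear.

For the third, note that under its assumptions $|e^\Psi|$ and all partial products of $\Pi_z$ are bounded. By Duhamel's formula on $M$, the error is bounded by an integral over time, and a sum over $k$, of the norms of $\pi_*$ applied to the remainders. Each remainder is a wave, since the kernel of $A_k$ has range $h^{1/4}$. It is dominated by the constant $h^{\varepsilon J-C}$. Lemma \ref{lem:moment} concludes the proof, if $J$ is large enough.
\end{proof}

\section{Proof of the estimate on tubes}\label{sec:tubes}
We now prove Proposition \ref{prop:tubes}. Since $q$ is arbitrary in Lemma \ref{lem:moment}, Markov's inequality gives, for any $M_0$ and with probability $1-O(h^\infty)$,
\begin{equation}\label{eq:wop}
\int\|\pi_*B_p\|^2dp\le h^{-2}\int\fw^2+h^{M_0}\Big(1+\int\fw^4\Big)^{1/2}.
\end{equation}
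We shall use polynomially many such bounds, none of which involves $u$ or $\cS$. They therefore hold simultaneously with probability $1-O(h^\infty)$, together with $N\le h^{-1/100}$.

Given $u$, let $v$ be as in Lemma \ref{lem:init}. For $\mathsf A=A_\cT$ or $A_\cS$, consider the polynomial
$$F(s)=\big\langle\big((1+is\mathsf A)U\big)^Lv,u\big\rangle .$$
As $\mathsf A$ is self-adjoint and bounded, $|F(s)|\le C$ for real $|s|\le L^{-1/2}$. By (\ref{eq:quasi}), $\|U^ku-u\|\le Th^{1/5}$ for $|k|\le L$. Hence
\begin{equation}\label{eq:der}
F'(0)=iL\big(\langle\mathsf Au,u\rangle+O(h^{1/12})\big),
\end{equation}
and our task is to bound $F'(0)$.

\begin{proof}[Proof of (a)]
Set $s_0=\log(1/h)/(Lr^2)$, so that $2s_0\le L^{-1/2}$. Apply Proposition \ref{prop:wkb} in the mild case, with $\cT_k=\cT$ and $z_k=z$ for all $k$. Let $\tilde F(z)$ be obtained from $F(z)$ by replacing each propagated state with $\pi_*B^z_p$. For $|z|\le2s_0$, expanding the product and using Lemma \ref{lem:visits} gives
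$$\int\prod_k|1+iza_\cT\circ\Phi^{k\tau}|^4\le(1+Cs_0r^2)^L\le h^{-C}.$$
We use (\ref{eq:wop}) for the average over the circle $|z|=2s_0$, which is legitimate by Minkowski's inequality. By Cauchy's formula, $\tilde F$ and its first two derivatives are at most $h^{-C}$ on the disc $|z|\le s_0$.

By the third part of Proposition \ref{prop:wkb}, $F-\tilde F$ is $O(h^{M_0-1})$ in mean square on $[-s_0,s_0]$. Its second derivative is at most $h^{-C}$ there. Taking $M_0$ large, we deduce that $|\tilde F|\le C$ on $[-s_0,s_0]$ and that $|F'(0)-\tilde F'(0)|\le1$.

The two-constants theorem in the two half-discs now gives
$$|\tilde F(z)|\le C\exp\big(C\log(1/h)\,|\operatorname{Im}z|/s_0\big),\qquad|z|\le s_0/2 .$$
So $|\tilde F|\le C$ on the disc of radius $s_0/\log(1/h)$, and $|\tilde F'(0)|\le C\log(1/h)/s_0=CLr^2$. We conclude by (\ref{eq:der}).
\end{proof}

\begin{proof}[Proof of (b)]
Fix an integer $K\ge100/\gamma$. For $\boldsymbol\cT=(\cT_1,\dots,\cT_K)\in\mathcal D_r^K$ and $k\le L$, set
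$$Z_k(\boldsymbol\cT)=\sum_{1\le k_1<\dots<k_K=k}A_{\cT_K}U^{k_K-k_{K-1}}\cdots A_{\cT_1}U^{k_1}.$$
Up to a factor $i^K$, each summand is the coefficient of $z_{k_1}\cdots z_{k_K}$ in an operator $\Pi_z$ of the sharp case. Extract this coefficient by Cauchy's formula, and sum. By Proposition \ref{prop:wkb}, $Z_k(\boldsymbol\cT)u_{p,n}$ is approximated to any order by $\pi_*$ of a single wave, dominated by
$$\fw=\sum_{k_1<\dots<k_K\le L}\ \prod_{i=1}^K\mathbf 1_{\operatorname{supp}a_{\cT_i}}\circ\Phi^{k_i\tau}.$$
Each term of $\fw^2$ involves between $K$ and $2K$ distinct times. Lemma \ref{lem:visits} thus gives $\int\fw^2\lesssim(Lr^2)^K+(Lr^2)^{2K}$. By (\ref{eq:wop}), for all $k$ and $\boldsymbol\cT$ at once,
$$\tn{Z_k(\boldsymbol\cT)}\lesssim h^{-1}(L^{1/2}r+Lr^2)^K .$$

Now let $\cS$ be as in the statement. Then $|\cS|(L^{1/2}r+Lr^2)\le2L^{17/20}$. The triangle inequality and Lemma \ref{lem:init} give
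$$\Big\|\sum_{\boldsymbol\cT\in\cS^K}Z_k(\boldsymbol\cT)v\Big\|\lesssim h^{-2}L^{17K/20}.$$
Expand the product defining $F$, and stop at the $K$-th occurrence of $\mathsf A=A_\cS$. We get
$$F(s)=P(s)+(is)^K\sum_{k\le L}\Big\langle\big((1+is\mathsf A)U\big)^{L-k}\sum_{\boldsymbol\cT\in\cS^K}Z_k(\boldsymbol\cT)v,\,u\Big\rangle,$$
where $P$ is a polynomial of degree less than $K$ with $P'(0)=F'(0)$.

For real $|s|\le L^{-9/10}$, the last term is $O(h^{-2}L^{1-K/20})=o(1)$. So $P$ is bounded on this interval, and Bernstein's inequality gives $|P'(0)|\le CKL^{9/10}$. By (\ref{eq:der}), $\langle A_\cS u,u\rangle=O(L^{-1/10})$.
\end{proof}

\section{From tubes to the wavelength scale}\label{sec:L4}
We now fix a metric $g\in\mathcal K_A$ for which Corollary \ref{cor:as} holds, and an admissible sequence $u=u_n$. We choose $h$ with $|\lambda_n-1/h|\le h$. The argument is deterministic. It uses the calculus only to first order, hence only an absolutely bounded number of derivatives of $g$, and we take $\kappa_0$ larger than this number. The constants no longer depend on $\kappa$.

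Let us first note that $(u_n)$ is quantum uniquely ergodic. A semiclassical measure is an invariant probability measure on $S^*M$. By (a), it gives mass at most $Cr^2$ to tubes of radius $r$, hence at most $Cr^3$ to balls of radius $r$. It is thus absolutely continuous, and equal to the Liouville measure by ergodicity.

\subsection{A local representation}
Near a point $w_0\in S^*M$, choose isothermal coordinates $x=(t,y)$ such that $w_0$ points in the direction $dt$. Write $g=\mathsf n^2(dt^2+dy^2)$. The symbol of our equation factors as $(\xi_t+\alpha)(\xi_t-\alpha)$, with $\alpha=(\mathsf n^2-\eta^2)^{1/2}$. We extend $\alpha$ to a bounded real symbol.

We use the usual reduction to an evolution equation (see \cite{KTZ} and \cite[Chapter 10]{Zw}). Solving a transport equation along the flow, we find a symbol $\mathsf q$, supported near $w_0$ and elliptic at $w_0$, such that $v=\Op_h(\mathsf q)u$ satisfies
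$$(hD_t-\alpha^w(t,y,hD_y))v=O_{L^2}(h^{5/4})\qquad\text{for }|t|\le t_0 .$$
Up to $O(h^{1/4})$, $v(t)$ is thus the unitary evolution of $f:=v(0)$, and $\|f\|\le C$. By the WKB formula for this evolution, for every $a$ supported close to $w_0$,
\begin{equation}\label{eq:T}
\Op_h(a)u=\mathsf Tf+O_{L^2}(h^{1/4}),\qquad\mathsf Tf(x)=h^{-1/2}\int e^{iS(x,\eta)/h}b(x,\eta)\hat f(\eta)\,d\eta .
\end{equation}
Here $\hat f$ is the semiclassical Fourier transform, and the amplitude $b$ has small support. The phase satisfies $|\nabla_xS|=\mathsf n$ and $\partial_y\partial_\eta S\in[1/2,2]$.

Fix a normalized Schwartz function $\psi$ whose Fourier transform is supported in $[-1,1]$. Put
$$\psi_{z,\zeta}(y)=h^{-1/4}\psi\Big(\frac{y-z}{\sqrt h}\Big)e^{i\zeta y/h},\qquad d\fm=|\langle f,\psi_{z,\zeta}\rangle|^2\frac{dz\,d\zeta}{2\pi h}.$$
For $\Omega\subset\R^2$, let $f_\Omega=\int_\Omega\langle f,\psi_{z,\zeta}\rangle\psi_{z,\zeta}\frac{dz\,d\zeta}{2\pi h}$. Then $f_{\R^2}=f$ and $\|f_\Omega\|^2\le\fm(\Omega)$.

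\begin{lemma}\label{lem:good}
There is a bounded set $\Omega$ with $\fm(\R^2\setminus\Omega)\le C\delta_h$ such that every dyadic square $Q$ of side $r\in[\sqrt h,1]$ satisfies $\fm(Q\cap\Omega)\le r\,\varpi(r)$. Here $\varpi(r)=Cr$ for $r\ge L^{-1/5}$, and $\varpi(r)=CL^{-1/50}$ otherwise.
\end{lemma}
\begin{proof}
Up to $O(h^{1/4})$, the measure $\fm$ is carried by a fixed small compact set, whose complement we discard. Let $\mathcal Q$ be a family of dyadic squares of side $r\ge h^{1/2-\varepsilon}$. We claim that there is $\cS\subset\mathcal D_r$ with $|\cS|\le C|\mathcal Q|$ and
\begin{equation}\label{eq:transfer}
\fm\Big(\bigcup\mathcal Q\Big)\le C\langle A_\cS u,u\rangle+C\big(\sqrt h/r+h^{1/4}\big).
\end{equation}

Let $\beta\ge0$ be a cutoff at scale $r$, equal to one on $\bigcup\mathcal Q$. Let $\beta_t$ be its transport by the flow of $\alpha$. By Egorov's theorem, up to the error in (\ref{eq:transfer}),
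$$\int\beta\,d\fm=\langle\beta^wf,f\rangle=\langle\beta_t^wv(t),v(t)\rangle .$$
Average over $t$, and localize $u$ within $r$ of $S^*M$. We obtain $\langle\Op_h(\tilde\beta)u,u\rangle$, where $\tilde\beta$ is a bounded symbol at scale $r$, supported within $Cr$ of $|\mathcal Q|$ geodesic segments. On these segments, the flows of $g$ and $g_\flat$ differ by much less than $r$. So $\tilde\beta\le C\sum_{\cT\in\cS}a_\cT$ for a suitable $\cS$, and the sharp G\aa rding inequality gives (\ref{eq:transfer}).

For $r\ge L^{-1/5}$, (\ref{eq:transfer}) and (a) give $\fm(Q)\le Cr^2$. For each dyadic $r\in[h^{1/2-\varepsilon},L^{-1/5}]$, discard the squares with $\fm(Q)>CrL^{-1/20}$. For a large enough constant, there are so few of them that (b) applies. Their total mass is then at most $C(L^{-1/20}+h^\varepsilon)$, and the sum over $r$ is at most $C\delta_h$. Finally, a smaller square lies in a square of side comparable to $h^{1/2-\varepsilon}$, and $h^{-\varepsilon}L^{-1/20}\le L^{-1/50}$.
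\end{proof}

\subsection{An $L^4$ estimate}
For an interval $I$, write $f_I$ for $f_{\Omega\cap\{\zeta\in I\}}$. Its Fourier transform is supported within $\sqrt h$ of $I$.

\begin{lemma}\label{lem:L4}
If $I$ runs over the dyadic intervals of a fixed length $r_0\le1$, then
$$\sum_I\|\mathsf Tf_I\|_{L^4}^4\le C(r_0+\delta_h^2)+o(1).$$
\end{lemma}
\begin{proof}
We recall H\"ormander's bilinear estimate \cite{Ho}. Let $\mathsf T_1,\mathsf T_2$ be as in (\ref{eq:T}), with amplitudes having a few bounded derivatives in $x$. If $\hat f_1,\hat f_2$ are supported in intervals at distance at least $r$, then
\begin{equation}\label{eq:bil}
\|\mathsf T_1f_1\cdot\mathsf T_2f_2\|_{L^2}^2\le Cr^{-1}\|f_1\|^2\|f_2\|^2 .
\end{equation}
Indeed, $S(x,\eta)+S(x,\eta')$ is a function of $x$ and of $(\eta+\eta',(\eta-\eta')^2)$. Its mixed Hessian is nondegenerate, because $\eta\mapsto\nabla_xS$ parametrizes an arc of circle. Integration by parts in $x$ and Schur's test give (\ref{eq:bil}). For $r$ comparable to $\sqrt h$, the same bound holds for any two intervals of length $O(\sqrt h)$, since then $\|\mathsf T_1f_1\|_{L^\infty}\le Ch^{-1/4}\|f_1\|$.

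Take a Whitney decomposition of $I\times I$. It writes $(\mathsf Tf_I)^2$ as a sum, over dyadic $r\in[\sqrt h,r_0]$, of products $\mathsf Tf_J\,\mathsf Tf_{J'}$. Here $J,J'$ have length $r$ and are at distance between $3r$ and $10r$, or merely at distance at most $10r$ for the smallest $r$. For a given $r$, two products whose intervals $J$ are more than $Cr$ apart have scalar product $O(h^{10})$, by integration by parts in $y$.

To estimate one product, split $f_J=\sum_kf_{J,k}$ according to whether $z\in[kr,(k+1)r)$. Let $m_{J,k}$ be the mass of the corresponding square in $\Omega$. Fix $\eta_J\in J$, and set
$$\mathsf w_k(x)=1+r^{-2}(\partial_\eta S(x,\eta_J)-kr)^2 .$$
On the frequency support, $\partial_\eta S(x,\eta_J)-\partial_\eta S(x,\eta)$ is $r$ times an admissible amplitude. Integrate by parts twice in $\eta$, using $h\le r^2$. This writes $\mathsf w_k\mathsf Tf_{J,k}$ as a bounded sum of operators as in (\ref{eq:bil}), applied to the functions $((y-kr)/r)^jf_{J,k}$ with $j\le2$. These functions have the same frequency support, and squared norm at most $Cm_{J,k}$. The same holds for $J'$, with the same weights.

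Since $\sum_k\mathsf w_k^{-1}\le C$, we have $|\mathsf Tf_J|^2\le C\sum_k\mathsf w_k^{-1}|\mathsf w_k\mathsf Tf_{J,k}|^2$. Hence (\ref{eq:bil}) gives
$$\|\mathsf Tf_J\,\mathsf Tf_{J'}\|_{L^2}^2\le\frac Cr\sum_{k,k'}\frac{m_{J,k}\,m_{J',k'}}{1+|k-k'|^2}\le C\varpi(r)\sum_km_{J,k}.$$
Sum over $J$, and use the triangle inequality in $r$. We get
$$\|\mathsf Tf_I\|_{L^4}^4\le C\Big(\sum_{r\le r_0}\varpi(r)^{1/2}\Big)^2\fm(\zeta\in I)+O(h).$$
It remains to note that $\sum_{r\le r_0}\varpi(r)^{1/2}\le C(r_0^{1/2}+\delta_h)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:planck}]
By (\ref{eq:T}) and Lemma \ref{lem:good}, $\Op_h(a)u=\mathsf Tf_\Omega+o_{L^2}(1)$. By Lemma \ref{lem:L4} with $r_0=1$, $\mathsf Tf_\Omega$ is bounded in $L^4$. A microlocal partition of unity gives the first statement.

For the second, Schur's test gives $\|[\Op_h(a),G_n]\|\le C_ah\|\nabla G_n\|_\infty=o(1)$. By a partition of unity and polarization, it is thus enough to prove that, for $a$ supported close to $w_0$,
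\begin{equation}\label{eq:goal}
\int G_n|\Op_h(a)u|^2-\int_{S^*M}G_n|a|^2\longrightarrow0 .
\end{equation}

Fix $r_0$. For each dyadic interval $I$ of length $r_0$, let $I^*$ be its union with its two neighbours. Put
$$\varrho_I=\mathsf Tf_I\,\overline{\mathsf Tf_{I^*}},\qquad\varrho=\sum_I\varrho_I .$$
If $I$ and $I'$ are not adjacent or equal, then $\mathsf Tf_I$ and $\mathsf Tf_{I'}$ are microlocalized in disjoint compact sets. The commutator bound then shows that
\begin{equation}\label{eq:rho}
\int G_n|\Op_h(a)u|^2=\int G_n\varrho+o(1).
\end{equation}

We claim that $\varrho$ is nearly equicontinuous in $L^2$. Suppose that $I^*$ and $I'^*$ are at distance at least $r_0$. For $|e|\le cr_0$, consider
$$\Gamma(e)=\int\varrho_I(x)\overline{\varrho_{I'}(x+e)}\,dx .$$
This is $h^{-2}$ times a fourfold integral in the frequencies, against an oscillatory integral in $x$ with phase
$$S(x,\eta)-S(x,\zeta)+S(x+e,\eta')-S(x+e,\zeta').$$
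The gradient of this phase is at least $c(r_0)(|\eta-\zeta|+|\eta'-\zeta'|)$, since chords of the two arcs have different directions. Its derivative in $e$ is $O(|\eta'-\zeta'|)$. Integration by parts and Schur's test give $|\nabla\Gamma|\le C(r_0)$.

For the remaining pairs $I,I'$, we use Lemma \ref{lem:L4}. Altogether,
$$\|\varrho-\varrho(\cdot+e)\|_{L^2}^2\le Cr_0+C(r_0)|e|+o(1).$$
Therefore, replacing $G_n$ in $\int G_n\varrho$ by its mollification at a fixed scale $s\le cr_0$ costs at most $Cr_0^{1/2}+C(r_0)s^{1/2}+o(1)$. In $\int_{S^*M}G_n|a|^2$, it costs $O(s)$. The mollified functions range over a compact set of continuous functions. So (\ref{eq:goal}) holds for them by quantum unique ergodicity, and (\ref{eq:rho}) holds for them as well. Letting $s\to0$ and then $r_0\to0$ proves (\ref{eq:goal}).
\end{proof}

\section{Consequences for local weak limits}\label{sec:lwl}
\subsection{Stationary waves with four moments}
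The next lemma uses the fact that a nonzero vector is a sum of two unit vectors in at most one way, as in Zygmund's $L^4$ estimate on the torus \cite{Zy}.

\begin{lemma}\label{lem:wick}
Let $f_1,\dots,f_K$ be jointly stationary random elements of $FP$, with $\E f_j(0)^4<\infty$. Suppose that, almost surely, the spatial average of $f_j(\cdot)f_k(\cdot+y)$ is $\delta_{jk}J_0(|y|)$. Then their joint moments of order at most four are those of $K$ independent fields with law $\mu_{Berry}$.
\end{lemma}
\begin{proof}
Independent fields with law $\mu_{Berry}$ satisfy the assumptions. So it is enough to show that the assumptions determine the moments.

Call a \emph{factor} any field obtained from some $f_j$ by a translation and a smooth Fourier multiplier. Factors are stationary and in $L^4$. The spatial average of a product of two factors is a constant, determined by the assumptions. Recall that, for stationary fields $F,F'$ in $L^2$, $\E F(0)F'(0)$ is the total mass of their cross-spectral measure. The atom of this measure at the origin is the expected product of the spatial averages of $F$ and $F'$.

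Let $I,I'$ be short closed arcs with $I\cap(\pm I')=\emptyset$. Consider four factors with spectra in $I,-I,I',-I'$. The product of the first two has spectrum in $I-I$, and that of the last two in $I'-I'$. These sets meet only at the origin. So the moment of these four factors is determined.

Now let $F$ and $F'$ be products of two factors, and let $0<|k|<2$. Write $k=\xi+\xi'$ with unit vectors $\xi\ne\pm\xi'$. Test the cross-spectral measure against a smooth function supported near $k$, and split the factors along short arcs. Only the arcs near $\pm\xi$ and $\pm\xi'$ contribute. We obtain integrals of moments of the kind just considered. Thus the cross-spectral measure is determined on the whole open disc $|k|<2$.

In a general fourth moment, split each factor along short closed arcs. If the four arcs meet pairwise, the sum of the spectra avoids the origin, and the term vanishes. Otherwise, two of the arcs are disjoint. The product of the two corresponding factors has spectrum in $|k|<2$, so the term is determined.

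In particular, on $|k|<2$, the spectral measure of a product of two factors is the same as in the Gaussian case. It gives no mass to the unit circle, so third moments vanish. First moments vanish because the spectrum of $f_j$ avoids the origin.
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{th:limits}]
Tightness, stationarity and the fact that $\nu$ is carried by $FP$ follow as in \cite{In}. They use only $\|(\lambda^{-2}\Delta_g+1)u\|\to0$. By the first part of Theorem \ref{th:planck}, the functions $u_n^2$ are uniformly integrable and $\int f(0)^4d\nu<\infty$.

Fix $y$, and let $Q_R(f)$ be the average appearing in the statement. Work in a chart, with a smooth frame field $\mathbf e(x)$. Up to $o(1)$ in $L^2$, we have
$$u(x+\lambda^{-1}\mathbf e(x)y)=\Op_{1/\lambda}(a)u(x),$$
where $a=e^{i\xi\cdot\mathbf e(x)y}$ near $S^*M$. The mean of $a$ over each unit circle is $J_0(|y|)$. Up to $o(1)$ in $L^1(dx)$, $Q_R(u_x)$ is therefore the average of $u\,\Op_{1/\lambda}(a)u$ over $B(x,R/\lambda)$.

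Test $Q_R(u_x)-J_0(|y|)$ against its sign, and exchange the integrals. This produces a bounded function $G$ with $\|\nabla G\|_\infty\le C\lambda/R$. The second part of Theorem \ref{th:planck} and a diagonal argument give
$$\lim_{R\to\infty}\limsup_{n\to\infty}\int|Q_R(u_x)-J_0(|y|)|\,dx=0 .$$
Averaging over the frames and using Fatou's lemma, we get $\int|Q_R-J_0(|y|)|\,d\nu\to0$. By the ergodic theorem, $Q_R$ converges almost surely. This proves the first statement for rational $y$. It extends to all $y$ by continuity, since $|\nabla f|^2$ has a finite spatial average. The second statement follows from Lemma \ref{lem:wick}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Every local weak limit has $\E f(0)^2=1$ and $\E f(0)^4=3$. H\"older's inequality gives $\E|f(0)|\ge1/\sqrt3$, whence the first claim. For the second, use the duality argument above, with $a=1$ near $S^*M$.
\end{proof}

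\begin{proof}[Proof of Theorem \ref{th:mix}]
First fix $K$, and take any $K$ real orthonormal elements of $E(\lambda_n)$. Theorem \ref{th:limits} applies to their normalized sums and differences. So their joint local weak limits satisfy the assumptions of Lemma \ref{lem:wick}, and
$$\E\Big(\frac1K\sum_jf_j(y)f_j(y')-J_0(|y-y'|)\Big)^2\le\frac2K .$$
By uniform integrability, the corresponding $L^1$ error before the limit is at most $\sqrt{2/K}+o(1)$. This holds uniformly in the choice of the $K$ functions, since the choice was arbitrary.

Split the $K_n$ functions into groups of $K$, and let $K\to\infty$ after $n$. We obtain
$$\frac1{K_n}\sum_j(u_{n,j})_x(y)\,(u_{n,j})_x(y')\longrightarrow J_0(|y-y'|)\qquad\text{in }L^1\text{ of the point and the frame}.$$
Given the point and the frame, the rescaled superposition is a centred Gaussian field with this covariance. So the expected local measure, which is tight, converges to $\mu_{Berry}$.

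We conclude as in \cite{ABL}. Any limit in law of the random local measures is a random stationary measure with mean $\mu_{Berry}$. The measure $\mu_{Berry}$ is ergodic \cite[Appendix B]{NS}, hence extremal among stationary measures. The limit is therefore almost surely $\mu_{Berry}$.
\end{proof}

\end{document}
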